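\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\om}{\omega}
\newcommand{\ov}{\overline}
\newcommand{\db}{\overline{\partial}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\fe}{\mathbf{e}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{The K\"ahler angle of Donaldson hypersurfaces}
\author{Claude}
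\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the bound $O(k^{-1/2})$ for the K\"ahler angle of Donaldson's symplectic hypersurfaces is optimal for a generic compatible almost complex structure in dimension at least ten. In any dimension, we give a necessary and sufficient condition on the Nijenhuis tensor for the existence of equidistributed hypersurfaces which improve this bound in mean square. The condition always holds in dimension six.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $X$ be a closed manifold of dimension $2n\geqslant4$ with a symplectic form $\om$, and let $L$ be a hermitian line bundle on $X$ with a unitary connection $\nabla$ of curvature $-2\pi i\om$. We fix an almost complex structure $J$ compatible with $\om$ and use the metric $\om(\cdot,J\cdot)$, with volume form $dv$. Set $V=\int_X\om^n/(n-1)!$.

By a hypersurface we mean a closed oriented submanifold $Z$ of real codimension two. Its K\"ahler angle $\theta:Z\to[0,\pi]$ is defined by $\om^{n-1}/(n-1)!\,|_Z=\cos\theta\,dv_Z$. The angle vanishes exactly where $TZ$ is $J$--invariant. We call
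\begin{equation}\label{defect}
\cE(Z)=\vol(Z)-\int_Z\frac{\om^{n-1}}{(n-1)!}=\int_Z(1-\cos\theta)\,dv_Z
\end{equation}
the defect of $Z$. More generally, an integral cycle will be an integral current $T$ of dimension $2n-2$ without boundary. Its defect is $\cE(T)=\M(T)-T(\om^{n-1}/(n-1)!)\geqslant0$, where $\M$ is the mass.

Donaldson \cite{Do} constructed, for $k$ large, symplectic hypersurfaces $Z_k$ Poincar\'e dual to $kc_1(L)$ such that $Z_k/k\to\om$ as currents and
\begin{equation}\label{don}
\sup_{Z_k}\theta=O(k^{-1/2}),\qquad\text{hence}\qquad\cE(Z_k)=O(1).
\end{equation}
We ask whether \eqref{don} is a limitation of the method or is imposed by $J$.

For a $(1,0)$--form $\alpha$, the form $N\alpha=(d\alpha)^{0,2}$ depends tensorially on $\alpha$. We say that $\alpha\in\Lambda^{1,0}_x$ is \emph{involutive} if $N\alpha\wedge\ov\alpha=0$. This means that the Nijenhuis tensor maps $\ker\alpha\times\ker\alpha$ to $\ker\alpha$. Let $\cC_x$ be the convex cone of real $(1,1)$--forms generated by the $\frac i2\alpha\wedge\ov\alpha$ with $\alpha\in\Lambda^{1,0}_x$ involutive. Our main result is the following alternative.

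\begin{theorem}\label{t1}
\textup{(a)} Assume that $\om_x\in\cC_x$ for all $x\in X$. Then for $k$ large there are symplectic hypersurfaces $Z_k$ dual to $kc_1(L)$ such that
\[
Z_k/k\longrightarrow\om,\qquad\cE(Z_k)\longrightarrow0.
\]
In particular the mean value of $\theta^2$ on $Z_k$ is $o(1/k)$.

\textup{(b)} Assume that $\om_x\notin\cC_x$ for some $x\in X$. Then there is $c>0$ such that every sequence of integral cycles with $T_k/k\to\om$ satisfies $\cE(T_k)\geqslant c$ for $k$ large. If the $T_k$ are hypersurfaces, then also $\sup_{T_k}\theta\geqslant ck^{-1/2}$ for $k$ large.
\end{theorem}

Which case occurs depends on the dimension. Let $m_k$ be the least mass of an integral cycle dual to $kc_1(L)$.

\begin{corollary}\label{t2}
\textup{(i)} If $n\leqslant3$, case \textup{(a)} holds for every compatible $J$, and $m_k=kV+o(1)$.

\textup{(ii)} If $n\geqslant4$, case \textup{(b)} holds for a $C^1$--open and $C^0$--dense set of compatible $J$.

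\textup{(iii)} If $n\geqslant5$, then for $J$ in a $C^1$--open and $C^\infty$--dense set there is $c>0$ such that $\cE(T)\geqslant c$ for every integral cycle with $\M(T)\geqslant1$. For these $J$ there are $C,c'>0$ such that, for $k$ large,
\[
kV+c\leqslant m_k\leqslant kV+C,
\]
and every hypersurface dual to $kc_1(L)$ has a point where $\theta\geqslant c'k^{-1/2}$.
\end{corollary}

To our knowledge, neither the optimality of \eqref{don} nor its improvement in dimension six was known. Borthwick--Uribe \cite{BU} and Shiffman--Zelditch \cite{SZ} gave other constructions of almost holomorphic sections, with an error of the same order as in \cite{Do}. Sena-Dias \cite{SD} bounded the amount of transversality that such sections can have. The closest obstruction is due to Kruglikov \cite{Kr}, who showed that a generic almost complex structure has no proper pseudoholomorphic submanifolds of complex dimension at least two. Corollary \ref{t2}\,(iii) is a quantitative form of this for hypersurfaces, uniform in the degree. The limit $m_k/k\to V$ is a case of a theorem of Federer \cite{Fe2}. For general riemannian metrics with a gap between the least integral mass and the least real mass, see \cite[5.11]{Fe2} and Liu \cite{Li}.

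The lower bound rests on the fact that the self--intersection of a cycle is determined by its homology class. This forces a cycle of mass $k$ and small defect to be nearly flat below the scale $k^{-1/2}$, and then its tangent planes must be nearly involutive. The principle that a concentrated solution of a linear system has rank one is familiar from Alberti \cite{Al} and De Philippis--Rindler \cite{DR}. The use of a conserved quadratic quantity is in the spirit of Serre's compensated integrability \cite{Se}. For the converse, we build sections whose zero sets are close, on most of $X$, to unions of involutive hyperplanes.

In Section \ref{s2}, we prove the self--intersection estimate and deduce Theorem \ref{main}. In Section \ref{s3}, we apply it to Theorem \ref{t1}\,(b) and prove Corollary \ref{t2}. Section \ref{s4} contains the construction for Theorem \ref{t1}\,(a). The letters $C,c$ stand for positive constants which may change from line to line.

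\section{The self--intersection estimate}\label{s2}

In the three lemmas of this section, the constants depend only on $(X,\om,J)$.

We normalize the norm of complex covectors by $|u+iv|^2=\frac12(|u|^2+|v|^2)$. A real $2$--form at a point has a normal form $A=\sum\lambda_l\,u_l\wedge v_l$, with $\lambda_l\geqslant0$ and $(u_l,v_l)_l$ orthonormal. We use the mass norm $|A|=\sum\lambda_l$, and set
\[
E(A)=|A|-\langle A,\om\rangle,\qquad Q(A)\,dv=A\wedge A\wedge\frac{\om^{n-2}}{(n-2)!}\,.
\]
The function $E$ is convex and positively homogeneous. Let $\cR$ be the set of all forms $\frac i2\alpha\wedge\ov\alpha$ with $\alpha$ of type $(1,0)$.

\begin{lemma}\label{lin}
For every real $2$--form $A$,
\begin{align}
|A^{0,2}|^2&\leqslant C|A|E(A),\label{lin1}\\
c\dist(A,\cR)^2&\leqslant Q(A)+C|A|E(A).\label{lin2}
\end{align}
If a real linear map $\Phi$ is within distance $r\leqslant1$ of a unitary map, then
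\begin{equation}\label{lin3}
E(\Phi^*A)\leqslant C\big(E(A)+r^2|A|\big).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $A=\frac i2\sum\zeta_l\wedge\ov\zeta_l$, and write $\zeta_l=a_l+\ov b_l$ with $a_l,b_l$ of type $(1,0)$. Then $A=P-P'+B$, where
\[
P=\tfrac i2\sum a_l\wedge\ov a_l,\quad P'=\tfrac i2\sum b_l\wedge\ov b_l,\quad
B=\tfrac i2\sum(a_l\wedge b_l-\ov a_l\wedge\ov b_l).
\]
Since $\langle A,\om\rangle=\sum(|a_l|^2-|b_l|^2)$, we have
\begin{equation}\label{rep}
|A|\leqslant\sum(|a_l|^2+|b_l|^2),\qquad E(A)\leqslant2\sum|b_l|^2.
\end{equation}
Both are equalities for $\zeta_l=\sqrt{\lambda_l}\,(u_l+iv_l)$, and we make this choice. The Cauchy--Schwarz inequality gives \eqref{lin1}, and more precisely $|B|^2+|P'|^2\leqslant C|A|E(A)$. By type, $Q(A)=Q(P-P')+Q(B)$. As $|P|\leqslant|A|$ and $|P'|=E(A)/2$, we obtain
\[
Q(A)\geqslant Q(P)-C|A|E(A).
\]
If $p_1\geqslant\dots\geqslant p_n\geqslant0$ are the eigenvalues of $P$, then
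\[
Q(P)=2\sum_{j<l}p_jp_l\geqslant\tfrac{2}{n-1}(p_2+\dots+p_n)^2\geqslant c\dist(P,\cR)^2.
\]
This proves \eqref{lin2}. Finally $|(\Phi^*\zeta_l)^{0,1}|\leqslant|b_l|+Cr|\zeta_l|$, so \eqref{lin3} follows from \eqref{rep} applied to $\Phi^*A$.
\end{proof}

For a $2$--form $A$, set $NA=(dA^{1,1})^{0,3}$. This is tensorial in $A$, and
\begin{equation}\label{N}
N(\alpha\wedge\ov\beta)=N\alpha\wedge\ov\beta\quad\text{for }\alpha,\beta\in\Lambda^{1,0},\qquad
(dA)^{0,3}=NA+\db A^{0,2}.
\end{equation}
In particular $N\om=0$, and $\cC_x$ is generated by the elements of $\cR$ killed by $N$.

We regard an integral cycle as a closed $2$--form with measure coefficients, $T=\xi\,\|T\|$, where $\xi$ is a unit simple $2$--covector. Then $\cE(T)=\int E(\xi)\,d\|T\|$. For a smooth $2$--form $\psi$, we write $(T,\psi)=\int\langle\xi,\psi\rangle\,d\|T\|$. The next lemma is the usual penalization argument (cf.\ \cite{Ek}).

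\begin{lemma}\label{pen}
There is $r_0\in(0,1]$ with the following property. For any integral cycle $T$ there is an integral current $R$ such that $T'=T+\partial R$ satisfies
\begin{equation}\label{pen1}
\M(T')\leqslant\M(T),\qquad\cE(T')+\M(R)\leqslant\cE(T),
\end{equation}
and
\begin{equation}\label{pen2}
\begin{aligned}
\|T'\|(B(x,r))&\leqslant C\,\M(T)\,r^{2n-2}&&\text{for }x\in X,\ r>0,\\
\|T'\|(B(x,r))&\geqslant c\,r^{2n-2}&&\text{for }x\in\supp T',\ r\leqslant r_0.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By the compactness theorem \cite[4.2.17]{Fe}, $\M(T+\partial R)+\M(R)$ attains its minimum over the integral currents $R$ of dimension $2n-1$. Comparison with $R=0$ gives \eqref{pen1}, since $\om$ is closed.

The flow of a vector field $Y$ during time $t$ changes $T'$ by the boundary of an integral current of mass at most $|t|\int|Y|\,d\|T'\|+o(t)$. By minimality, the first variation of $T'$ along $Y$ is bounded by $\int|Y|\,d\|T'\|$. So after an isometric embedding of $X$ in a euclidean space, $T'$ defines an integral varifold with mean curvature bounded by $C$. Now \eqref{pen2} follows from the monotonicity formula \cite[\S17]{Si}.
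\end{proof}

\begin{lemma}\label{smooth}
Let $T$ be an integral cycle, $M=\M(T)$ and $\cE=\cE(T)$. If $r_0$ is small enough, independently of $T$, then for $0<r\leqslant r_0$ there is a smooth closed real $2$--form $A$, cohomologous to $T$, such that
\begin{gather}
\int_X|A|\,dv\leqslant CM,\qquad\sup_X|A|\leqslant CMr^{-2},\qquad\vol(\supp A)\leqslant CMr^2,\label{sm1}\\
\int_XE(A)\,dv\leqslant C(\cE+Mr^2),\label{sm2}\\
\int_X|NA|\,dv\leqslant C\big(r^{-1}\sqrt{M\cE}+Mr\big),\label{sm3}\\
|(A-T,\psi)|\leqslant C(\cE+Mr)\,\|\psi\|_{C^1}.\label{sm4}
\end{gather}
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_m$ be vector fields which span $TX$. For $u\in\R^m$, let $f_u$ be the time one flow of $\sum u_jY_j$. Fix a smooth probability density $\rho$ with compact support in the unit ball of $\R^m$. On forms of any degree, set
\[
S_r=\int f_{ru}^*\,\rho(u)\,du.
\]
The map $u\mapsto r^{-1}\exp_x^{-1}f_{ru}(x)$ depends smoothly on $(r,x,u)$ up to $r=0$, where it is the surjective linear map $u\mapsto\sum u_jY_j(x)$. For $r\leqslant r_0$ it is therefore a submersion on the unit ball. Integrating along its fibers, we see that $S_r$ has a smooth kernel $K_r(x,y)$, supported in $\dist(x,y)\leqslant Cr$, with
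\begin{equation}\label{ker}
|K_r|\leqslant Cr^{-2n},\qquad|\nabla_yK_r|\leqslant Cr^{-2n-1}.
\end{equation}

Take $A=S_rT'$, with $T'$ as in Lemma \ref{pen}. It is closed and cohomologous to $T$. The first two bounds in \eqref{sm1} follow from \eqref{pen1}, \eqref{pen2} and \eqref{ker}. By the lower bound in \eqref{pen2}, $\supp T'$ is covered by at most $CMr^{2-2n}$ balls of radius $r$, which gives the third.

By \eqref{lin3}, each $f_{ru}^*T'$ has defect at most $C(\cE+Mr^2)$. Since $E$ is convex, we get \eqref{sm2}.

Since $f_{ru}^*$ commutes with $N$ up to $O(r)$, the $L^1$ norm of $NA-S_r(NT')$ is at most $CMr$. By \eqref{N}, $NT'=-\db(T')^{0,2}$. By \eqref{lin1} and the Cauchy--Schwarz inequality, $(T')^{0,2}$ has total mass at most $C\sqrt{M\cE}$. Integrating by parts against $K_r$ and using \eqref{ker}, we get \eqref{sm3}.

Finally $|(A-T',\psi)|\leqslant CMr\|\psi\|_{C^1}$ and $|(T'-T,\psi)|\leqslant C\,\M(R)\|\psi\|_{C^1}$. With \eqref{pen1}, this gives \eqref{sm4}.
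\end{proof}

All our lower bounds come from the next statement.

\begin{theorem}\label{main}
Let $\psi$ be a smooth real $2$--form such that $\langle\psi_x,B\rangle\geqslant0$ for all $x\in X$ and $B\in\cC_x$. For every $\varepsilon>0$ there is $c>0$ such that every integral cycle with $\M(T)\geqslant1$ and $\cE(T)\leqslant c$ satisfies
\begin{equation}\label{main1}
(T,\psi)\geqslant-\varepsilon\,\M(T).
\end{equation}
\end{theorem}

\begin{proof}
Let $0<t\leqslant r_0^2$, and assume that $M=\M(T)\geqslant1$ and $\cE(T)\leqslant t^2$. Apply Lemma \ref{smooth} with $r=(t/M)^{1/2}\leqslant t^{1/2}$.

The integral $\int Q(A)\,dv$ is a quadratic function of the cohomology class of $T$, and this class has norm at most $CM$. So \eqref{lin2}, \eqref{sm1} and \eqref{sm2} give
\begin{equation}\label{self}
\int_X\dist(A,\cR)^2\,dv\leqslant CM^2+CMr^{-2}(t^2+t)\leqslant CM^2.
\end{equation}
The support of $A$ has volume at most $Ct$. By \eqref{self}, the Cauchy--Schwarz inequality and \eqref{sm3},
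\begin{equation}\label{flat}
\int_X\big(\dist(A,\cR)+|NA|\big)\,dv\leqslant CMt^{1/2}.
\end{equation}

If $B\in\cR$ and $NB=0$, then $\langle\psi,B\rangle\geqslant0$. By compactness and homogeneity, for each $\eta>0$ there is $C_\eta$ such that every real $2$--form $B$, at every point of $X$, satisfies
\[
\langle\psi,B\rangle\geqslant-\eta|B|-C_\eta\big(\dist(B,\cR)+|NB|\big).
\]
We apply this to $A$ and integrate. By \eqref{sm1}, \eqref{sm4} and \eqref{flat},
\[
(T,\psi)\geqslant-C\eta M-C\big(C_\eta+\|\psi\|_{C^1}\big)Mt^{1/2}.
\]
It remains to choose first $\eta$, then $t$, and to set $c=t^2$.
\end{proof}

\section{Applications of Theorem \ref{main}}\label{s3}

The unit involutive covectors form a compact subset of $\Lambda^{1,0}$, and $\langle\frac i2\alpha\wedge\ov\alpha,\om\rangle=1$ on this set. Hence each cone $\cC_x$ is closed. By Carath\'eodory's theorem, $\om_x\in\cC_x$ if and only if
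\begin{equation}\label{dec}
\om_x=\tfrac i2\sum_{j=1}^{q}\alpha_j\wedge\ov\alpha_j,\qquad q=n^2,
\end{equation}
with involutive $\alpha_j$, some of which may vanish. Necessarily $|\alpha_j|\leqslant1$.

\begin{proof}[Proof of Theorem \ref{t1}\,\textup{(b)}]
Let $\om_x\notin\cC_x$. There is a $2$--form $\psi_x$ which is nonnegative on $\cC_x$ and satisfies $\langle\psi_x,\om_x\rangle<0$. After adding a small multiple of $\om_x$, we may assume that it is positive on $\cC_x\smallsetminus\{0\}$. A smooth extension keeps both strict inequalities near $x$. Multiplying by a cut--off function, we get a form $\psi$ as in Theorem \ref{main}, with $\int\langle\om,\psi\rangle\,dv=-2\varepsilon V$ for some $\varepsilon>0$. Let $c$ be the corresponding constant.

Suppose that $\cE(T_k)\leqslant c$ along a subsequence. Along it $\M(T_k)/k\to V$, and \eqref{main1} gives $-2\varepsilon V\geqslant-\varepsilon V$, a contradiction. Thus $\cE(T_k)\geqslant c$ for $k$ large. If the $T_k$ are hypersurfaces, \eqref{defect} gives
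\begin{equation}\label{angle}
\tfrac12\sup_{T_k}\theta^2\geqslant\frac{\cE(T_k)}{kV(1+o(1))+\cE(T_k)}\geqslant\frac{c}{kV(1+o(1))+c}\,,
\end{equation}
and we conclude by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{t2}]
(i) We check that $\om_x\in\cC_x$; the rest is Theorem \ref{t1}\,(a), proved in Section \ref{s4}. If $n=2$, every covector is involutive. If $n=3$, fix a nonzero $\Omega\in\Lambda^{0,3}_x$, and define an endomorphism $H$ of $\Lambda^{1,0}_x$ by $N\alpha\wedge\ov\beta=\langle H\alpha,\beta\rangle\,\Omega$. Since $N\om=0$, the trace of $H$ vanishes. The numerical range of $H$ is convex, by the Toeplitz--Hausdorff theorem, so it contains $0$. Hence there is a unit involutive $\alpha_1$. The compression of $H$ to $\alpha_1^\perp$ again has trace zero. Repeating the argument, we get a unitary basis of involutive covectors, so $\om_x\in\cC_x$.

For the other two statements, we need the possible values of $N$ at a point $x$. Take Darboux coordinates $z$ centered at $x$ in which $J_x$ is standard. The compatible structures are those whose $(1,0)$--forms are spanned by $dz_a+\sum_bm_{ab}\,d\ov z_b$, with $m$ symmetric and $\|m\|<1$. If $m(0)=0$, then at $x$
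\begin{equation}\label{jet}
N(dz_a)=\sum_b\db m_{ab}\wedge d\ov z_b.
\end{equation}
For $F=\Lambda^{0,1}_x$, the Koszul sequence $F\otimes S^2F\to\Lambda^2F\otimes F\to\Lambda^3F$ is exact. So \eqref{jet} maps the space of $1$--jets of $m$ linearly onto
\[
\mathcal N=\Big\{N:\ \sum_aN(dz_a)\wedge d\ov z_a=0\Big\}.
\]

(iii) The choice $m_{1b}=m_{b1}=\ov z_l$, with $b,l\geqslant2$ and the other entries zero, gives $N(dz_1)=d\ov z_l\wedge d\ov z_b$. By unitary invariance, the involutivity of a given $\alpha\neq0$ therefore imposes $(n-1)(n-2)$ independent real linear conditions on $N\in\mathcal N$. The line $\C\alpha$ depends on $2(n-1)$ real parameters. Thus, in a Darboux chart, the $1$--jets of $J$ for which $\cC_x\neq\{0\}$ form a semialgebraic set of codimension at least
\begin{equation}\label{codim}
(n-1)(n-4)\geqslant4.
\end{equation}
Let $\Sigma_J$ be the closed set of points where $\cC_x\neq\{0\}$. By the jet transversality theorem, for a $C^\infty$--dense set of $J$ it is covered by countably many submanifolds of codimension at least $4$.

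Let $\mathcal U$ be the set of $J$ for which there is no $(2n-2)$--dimensional current $S$ with
\begin{equation}\label{S}
\partial S=0,\qquad\supp S\subset\Sigma_J,\qquad\M(S)\leqslant1=S\big(\om^{n-1}/(n-1)!\big).
\end{equation}
A normal current of dimension $2n-2$ vanishes if its support is $\mathcal H^{2n-2}$--negligible \cite[4.1.20]{Fe}. Hence $\mathcal U$ is $C^\infty$--dense. If $J_l\to J$ in $C^1$, every limit of points of $\Sigma_{J_l}$ lies in $\Sigma_J$, so \eqref{S} passes to weak limits. Hence $\mathcal U$ is $C^1$--open.

Let $J\in\mathcal U$, and suppose that there are integral cycles with $\M(T_l)\geqslant1$ and $\cE(T_l)\to0$. Let $S$ be a weak limit of a subsequence of $T_l/\M(T_l)$. If $\psi$ is supported in $X\smallsetminus\Sigma_J$, Theorem \ref{main} applies to both $\psi$ and $-\psi$, and $(S,\psi)=0$. So $S$ satisfies \eqref{S}, a contradiction. This proves the gap $\cE(T)\geqslant c$. The remaining assertions follow from \eqref{don} and \eqref{angle}.

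(ii) By \eqref{dec}, the condition $\om_x\in\cC_x$ is closed in the $1$--jet of $J$, which gives the openness. Any $1$--jet of $m$ with $m(0)=0$ can be produced by a $C^0$--small change near $x$. So it suffices to find one $N\in\mathcal N$ with $\om_x\notin\cC_x$. For $n\geqslant5$ this follows from \eqref{codim}.

For $n=4$, write $e_{ab}=d\ov z_a\wedge d\ov z_b$, let $(a_1,a_2,a_3)=(4,-2+i,-2-i)$, and set
\begin{align*}
N(dz_1)&=a_1(e_{14}+e_{23}),&N(dz_2)&=a_2(e_{24}+e_{31}),\\
N(dz_3)&=a_3(e_{34}+e_{12}),&N(dz_4)&=0.
\end{align*}
Then $N\in\mathcal N$, since $\sum a_j=0$. Let $\alpha=\sum x_j\,dz_j\neq0$ be involutive. The coefficient of $d\ov z_1\wedge d\ov z_2\wedge d\ov z_3$ in $N\alpha\wedge\ov\alpha$ is $\sum_{j\leqslant3}a_j|x_j|^2$. Its vanishing gives $|x_1|=|x_2|=|x_3|$. Since $N\alpha$ is divisible by $\ov\alpha$, we also have $(N\alpha)^2=0$, that is $\sum_{j\leqslant3}a_j^2x_j^2=0$. As $|a_1|^2=16>10=|a_2|^2+|a_3|^2$, this forces $x_1=x_2=x_3=0$. Thus $\cC_x$ is the ray of $\frac i2dz_4\wedge d\ov z_4$, which does not contain $\om_x$.
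\end{proof}

\begin{rem}
Two points are not decided by our results. In case (a), we improve \eqref{don} in mean square only, and we do not know whether $\sup\theta=o(k^{-1/2})$ can always be achieved. In dimension eight, our lower bound uses the hypothesis $T_k/k\to\om$.
\end{rem}

\section{Hypersurfaces of small defect}\label{s4}

From now on we assume that $\om_x\in\cC_x$ for all $x$, and we keep $q=n^2$. The construction depends on a parameter $\delta\in(0,1)$. The constants $C,c$ are independent of $k$ and $\delta$, and $C_\delta$ is independent of $k$. The symbol $o(1)$ refers to $k\to\infty$ with $\delta$ fixed.

\subsection{The local model}
On $\C^q$, with coordinates $W_j$, set
\[
\Gamma=\tfrac\pi2\sum_j(W_j\,d\ov W_j-\ov W_j\,dW_j),\qquad
D_j=\frac{\partial}{\partial W_j}-\tfrac\pi2\ov W_j,\qquad
\ov D_j=\frac{\partial}{\partial\ov W_j}+\tfrac\pi2W_j.
\]
Then $d+\Gamma=\sum(dW_j\,D_j+d\ov W_j\,\ov D_j)$ and $[\ov D_l,D_j]=-\pi\delta_{jl}$. So if $G$ is killed by all the $\ov D_l$,
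\begin{equation}\label{comm}
\ov D_lD_j^2G=-2\pi\,\delta_{jl}\,D_jG.
\end{equation}
The magnetic translations $G\mapsto e^{i\pi\operatorname{Im}(\ov b\cdot W)}G(W-b)$, $b\in\C^q$, commute with $D_j$ and $\ov D_j$.

In one variable, let $\vartheta(W)=\sigma(W)e^{-\pi|W|^2/2}$, where $\sigma$ is the Weierstrass function of $\Z+i\Z$. Then $\ov D\vartheta=0$, and $\vartheta$ has simple zeros exactly on the lattice. For $b$ in the lattice, $\sigma(W+b)=\pm\sigma(W)e^{\pi\ov b(W+b/2)}$, so the magnetic translation by $b$ sends $\vartheta$ to $\pm\vartheta$. Hence $|\vartheta|$ and $|D^2\vartheta|$ are periodic. Since $\vartheta$ is odd, so is $D^2\vartheta$, which therefore vanishes on the lattice. It follows that $|D^2\vartheta|\leqslant C|\vartheta|$.

Let $\Theta_0=\prod_j\vartheta(W_j)$, and let $\Theta_b$ be its magnetic translate by $b\in\C^q$. Then
\begin{equation}\label{theta}
\ov D_j\Theta_b=0,\qquad|\Theta_b|\leqslant C,\qquad|D_j^2\Theta_b|\leqslant C|\Theta_b|.
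\end{equation}
Set
\[
\varepsilon(\delta)=\int_{\C^q/(\Z+i\Z)^q}\frac{\delta^2}{\delta^2+|\Theta_0|^2}\,.
\]
By dominated convergence, $\varepsilon(\delta)\to0$ as $\delta\to0$.

The Bargmann kernel $K(W,W')=\exp\pi(W\cdot\ov{W'}-\frac12|W|^2-\frac12|W'|^2)$ reproduces $\Theta_b$, and $|K|=e^{-\pi|W-W'|^2/2}$. For an open set $\Omega\subset\C^q$, set
\begin{equation}\label{G}
G(W)=\int_\Omega K(W,W')\,\Theta_b(W')\,dW'.
\end{equation}
We have $\ov D_jK=0$ and $D_jK=\pi(\ov{W'_j}-\ov W_j)K$. So $\ov D_jG=0$, and for each monomial $\mathcal D$ in the $D_j,\ov D_j$,
\begin{equation}\label{Gest}
|\mathcal DG|\leqslant Ce^{-\dist(W,\Omega)^2},\qquad
|\mathcal D(G-\Theta_b)|\leqslant Ce^{-\dist(W,\C^q\smallsetminus\Omega)^2},
\end{equation}
uniformly in $b$ and $\Omega$.

For each $x\in X$, choose Darboux coordinates $z$ centered at $x$ in which $J_x$ is standard, with bounds uniform in $x$. Let $\partial_0,\db_0$ be the operators of the standard complex structure. We fix a decomposition \eqref{dec} and view the $\alpha_j$ as linear functions of $z$. By \eqref{dec}, the map $(\alpha_j):\C^n\to\C^q$ is an isometric embedding.

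\begin{lemma}\label{chart}
On a ball of uniform radius around $x$, there are complex functions $w_j=\alpha_j+O(|z|^2)$ and $\nu_j=O(|z|)$, $1\leqslant j\leqslant q$, a $1$--form $\beta=O(|z|^2)$ and a frame $\fe$ of $L$ such that
\begin{gather}
\db w_j-\nu_j\,\db\ov w_j=O(|z|^2),\label{ch1}\\
\nabla\fe=(w^*\Gamma+\beta)\,\fe,\qquad\beta^{0,1}=O(|z|^3),\qquad|\fe|=1+O(|z|^3).\label{ch2}
\end{gather}
These estimates, and the bounds on the derivatives of $w_j,\nu_j,\beta$, are uniform in $x$.
\end{lemma}

\begin{proof}
Since $\alpha_j$ is involutive, $N\alpha_j=-\lambda_j\wedge\ov\alpha_j$ for some $\lambda_j\in\Lambda^{0,1}_x$. We take $\lambda_j$ of least norm, so that $|\lambda_j|\leqslant C$. Let $\nu_j$ be the linear function with $d\nu_j=\lambda_j$. Consider the $(0,1)$--form $\eta=\db\alpha_j-\nu_j\,\db\ov\alpha_j$, where $\alpha_j$ now denotes the linear function. It vanishes at $x$. The identity $(dd\alpha_j)^{0,2}=0$ shows that $\db\,\db\alpha_j=-N\alpha_j$ at $x$, so $\db\eta$ vanishes at $x$ too. Hence the linear part of $\eta$ is a $\db_0$--closed $(0,1)$--form. It equals $\db_0p_j$ for a homogeneous quadratic polynomial $p_j$. Then $w_j=\alpha_j-p_j$ satisfies \eqref{ch1}.

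The closed real form $\kappa=\om-\frac i2\sum dw_j\wedge d\ov w_j$ vanishes at $x$. By \eqref{ch1},
\[
\kappa^{0,2}=-\tfrac i2\sum_j\db w_j\wedge\db\ov w_j=O(|z|^2).
\]
So the linear part of $\kappa$ is a closed real $(1,1)$--form for the standard structure. It equals $i\partial_0\db_0u$ for a real homogeneous cubic polynomial $u$. By the Poincar\'e lemma,
\[
-2\pi i\om=d(w^*\Gamma)-2\pi i\kappa=d\big(w^*\Gamma+\pi(\db_0u-\partial_0u)+\gamma\big),
\]
with $\gamma=O(|z|^3)$ imaginary. Let $\fe_0$ be a unitary frame of $L$ whose connection form is this primitive, and set $\fe=e^{-\pi u}\fe_0$. Then $\beta=-2\pi\,\partial_0u+\gamma$. Since $J$ differs from the standard structure by $O(|z|)$, we get \eqref{ch2}.
\end{proof}

\subsection{A global section}
The point of the next proposition is that on most of $X$, $\db s$ is small wherever $s$ is small.

\begin{proposition}\label{sec}
For $k$ large, there are a section $s$ of $L^k$ and an open set $X'\subset X$, with $\vol(X\smallsetminus X')=o(1)$, such that
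\begin{gather}
|s|+k^{-1/2}|\nabla s|+k^{-1}|\nabla^2s|+|\db s|\leqslant C\quad\text{on }X,\label{sec1}\\
|\db s|\leqslant C|s|+o(1)\quad\text{uniformly on }X',\label{sec2}\\
\int_{X'}\frac{\delta^2}{\delta^2+|s|^2}\,dv\leqslant\varepsilon(\delta)\vol(X)+o(1).\label{sec3}
\end{gather}
\end{proposition}

\begin{proof}
Fix a smooth triangulation of $X$. In each top dimensional simplex, take the open cubes $U$ of a grid of mesh $k^{-2/5}$ which are contained in it. Let $U_l$ be the set of points of $U$ at distance more than $l\,k^{-9/20}$ from $X\smallsetminus U$. Let $X'$ be the union of the sets $U_3$. Its complement has volume $O(k^{-1/20})$.

Fix a cube $U$, apply Lemma \ref{chart} at its center, and set $W=\sqrt k\,w:U\to\C^q$. On $U$ we have $|z|\leqslant Ck^{-2/5}$, so $W$ multiplies distances by $(1+o(1))\sqrt k$. By averaging over $b$ in a fundamental domain, we can choose $b$ with
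\begin{equation}\label{b}
\int_U\frac{\delta^2}{\delta^2+|\Theta_b\circ W|^2}\,dv\leqslant\varepsilon(\delta)\vol(U).
\end{equation}
Let $\Omega$ be the $k^{1/20}$--neighborhood of $W(U_3)$, and define $G$ by \eqref{G}. By \eqref{Gest},
\begin{equation}\label{tails}
(\mathcal DG)\circ W=O(k^{-\infty})\ \text{ on }U\smallsetminus U_1,\qquad
\big(\mathcal D(G-\Theta_b)\big)\circ W=O(k^{-\infty})\ \text{ on }U_3.
\end{equation}
Let $\chi$ be a cut--off function with compact support in $U$, equal to $1$ on $U_1$, whose first two derivatives are $O(k)$. Omitting the composition with $W$, set
\[
F=G+\frac1{2\pi}\sum_j\nu_j\,D_j^2G,\qquad s=\chi F\,\fe^k\quad\text{on }U.
\]
We set $s=0$ outside the cubes. By \eqref{tails}, the terms involving derivatives of $\chi$ are $O(k^{-\infty})$.

Since $W^*\Gamma=k\,w^*\Gamma$, we have $\nabla(F\fe^k)=\big((d+W^*\Gamma)F+k\beta F\big)\fe^k$. By Lemma \ref{chart}, on $U$,
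\[
|\fe^k|=1+O(k^{-1/5}),\quad k\beta=O(k^{1/5}),\quad k\nabla\beta=O(k^{3/5}),\quad k\beta^{0,1}=O(k^{-1/5}).
\]
Together with \eqref{Gest}, this gives the bounds for $s$, $\nabla s$ and $\nabla^2s$. By \eqref{comm}, the $(0,1)$--part of $(d+W^*\Gamma)F$ is
\[
\frac1{2\pi}\sum_jD_j^2G\;\db\nu_j+\sum_jD_jG\,\big(\db W_j-\nu_j\,\db\ov W_j\big)
+\frac1{2\pi}\sum_{j,l}\nu_j\,D_lD_j^2G\;\db W_l.
\]
By \eqref{ch1}, the last two sums are $O(\sqrt k\,|z|^2)=O(k^{-3/10})$. Therefore
\begin{equation}\label{dbs}
|\db s|\leqslant C\sum_j|D_j^2G|+o(1)\quad\text{on }U,
\end{equation}
which completes \eqref{sec1}. On $U_3$, \eqref{tails} gives $|s|=|\Theta_b|+o(1)$. Now \eqref{sec2} follows from \eqref{theta}, \eqref{tails} and \eqref{dbs}, and \eqref{sec3} follows from \eqref{b}.
\end{proof}

\subsection{Random perturbation}
We perturb $s$ by Donaldson's concentrated sections \cite[Proposition 11]{Do}. Set $\ell=\log k$. For $y\in X$, take the Darboux coordinates $z$ at $y$ and a unitary frame $\fe_y$ of $L$ with connection form $\frac\pi2\sum(z_a\,d\ov z_a-\ov z_a\,dz_a)$. Set
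\[
\varphi_{y,0}=\chi_0(\sqrt k\,|z|/\ell)\,e^{-\pi k|z|^2/2}\,\fe_y^k,\qquad
\varphi_{y,a}=\sqrt k\,z_a\,\varphi_{y,0}\quad(1\leqslant a\leqslant n),
\]
where $\chi_0$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Apart from the cut--off, these sections are holomorphic for the standard structure, which differs from $J$ by $O(|z|)$. Hence each of them satisfies
\begin{equation}\label{peak}
|\varphi|+k^{-1/2}|\nabla\varphi|+k^{-1}|\nabla^2\varphi|+|\db\varphi|\leqslant Ce^{-k\dist(\cdot,y)^2}.
\end{equation}
Their jets $(\varphi,k^{-1/2}\partial\varphi)$ form an orthonormal basis at $y$. By \eqref{peak}, they remain a uniformly nondegenerate basis on $B(y,c_0k^{-1/2})$, for a small constant $c_0\leqslant1$.

Let $I$ be a maximal $c_0k^{-1/2}$--separated subset of $X$, and let $\mu$ run over the pairs $(y,a)$ with $y\in I$. The sum over $\mu$ of the left side of \eqref{peak} is at most $C$. Let $g_\mu$ be independent standard complex Gaussian variables, and set
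\[
\tau=s+\delta\sum_\mu g_\mu\varphi_\mu,\qquad Z=\tau^{-1}(0).
\]
At each point, $\tau$ has variance between $c\delta^2$ and $C\delta^2$, and the law of $(\tau,k^{-1/2}\partial\tau)$ has density at most $C_\delta$. By Sard's theorem, $\tau$ is almost surely transverse to zero, and then $Z$ is a hypersurface dual to $kc_1(L)$.

\begin{lemma}\label{mean}
For $k$ large, depending on $\delta$,
\[
\Ex\,\cE(Z)\leqslant C\varepsilon(\delta),\qquad
\Ex\int_X\frac{|\nabla\tau|}{|\tau|}\,dv\leqslant C_\delta\sqrt k.
\]
\end{lemma}

\begin{proof}
Let $A=\frac i2\nabla\tau\wedge\ov{\nabla\tau}$. Along $Z$, the normal Jacobian of $\tau$ is $|A|$, and $(1-\cos\theta)|A|=E(A)$. By \eqref{rep}, $E(A)\leqslant2|\db\tau|^2$. Let $p(x)$ be the density of $\tau(x)$ at $0$. The Kac--Rice formula \cite[Chapter 6]{AW} gives
\[
\Ex\,\cE(Z)\leqslant2\int_X\Ex\big(|\db\tau(x)|^2\ \big|\ \tau(x)=0\big)\,p(x)\,dv(x).
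\]
We have $p\leqslant C\delta^{-2}e^{-c|s|^2/\delta^2}$. Given $\tau(x)=0$, the vector $(g_\mu)$ is Gaussian, with covariance at most the identity and with mean of norm at most $C|s(x)|/\delta$. Since $\sum|\db\varphi_\mu|^2\leqslant C$, we get
\[
\Ex\,\cE(Z)\leqslant C\int_X\delta^{-2}\big(|\db s|^2+|s|^2+\delta^2\big)\,e^{-c|s|^2/\delta^2}\,dv.
\]
By \eqref{sec1}, the set $X\smallsetminus X'$ contributes $o(1)$. By \eqref{sec2}, the integrand on $X'$ is at most $C\delta^2/(\delta^2+|s|^2)+o(1)$. So the first bound follows from \eqref{sec3}.

The second bound follows from H\"older's inequality, since $\Ex|\nabla\tau|^3\leqslant Ck^{3/2}$ and $\Ex|\tau|^{-3/2}\leqslant C_\delta$ at each point.
\end{proof}

To make $Z$ symplectic, we use the Lov\'asz local lemma \cite{EL} in the following form \cite{HSS}. Consider finitely many events, each determined by a subset of a finite family of independent variables. Assume that each event shares variables with at most $D$ of them and has probability at most $p(1-p)^D$, where $0<p<1$. Then the event $\mathcal G$ that none occurs has positive probability. Moreover, if an event $\mathcal B$ shares variables with at most $D$ of them, then
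\begin{equation}\label{lll}
\Pb(\mathcal B\mid\mathcal G)\leqslant(1-p)^{-D}\,\Pb(\mathcal B).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}\,\textup{(a)}]
For $y\in I$, the restriction of $\tau$ to $B(y,2k^{-1/2})$ depends on $O(\ell^{2n})$ of the $g_\mu$. Let $\mathcal B_y$ be the event that one of these has modulus greater than $\ell$, or that there is $x\in B(y,k^{-1/2})$ with $\tau(x)=0$ and $|\nabla\tau(x)|\leqslant k^{1/4}$.

The first alternative has probability $O(\ell^{2n}e^{-\ell^2})$. Suppose that only the second one holds. Then $|\nabla^2\tau|\leqslant C\ell k$ on $B(y,2k^{-1/2})$, so on $B(x,k^{-3/4})$ we have
\begin{equation}\label{small}
|\tau|\leqslant C\ell k^{-1/2},\qquad k^{-1/2}|\partial\tau|\leqslant C\ell k^{-1/4}.
\end{equation}
Thus \eqref{small} holds on a fraction at least $ck^{-n/2}$ of $B(y,2k^{-1/2})$. At a given point, \eqref{small} has probability at most $C_\delta\,\ell^{2n+2}k^{-1-n/2}$. By Markov's inequality,
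\[
\Pb(\mathcal B_y)\leqslant C_\delta\,\ell^{2n+2}k^{-1}.
\]

For $k$ large, the local lemma applies with $D=O(\ell^{2n})$ and $p=k^{-1/2}$, and the factor in \eqref{lll} is at most $2$. On $\mathcal G$, we have $|\nabla\tau|>k^{1/4}$ and $|\db\tau|\leqslant C\ell$ along $Z$. Hence $|\db\tau|<|\partial\tau|$ there, so $\cos\theta>0$ and $Z$ is symplectic.

Partition $X$ into Borel sets, each contained in one of the balls $B(y,k^{-1/2})$, $y\in I$. Both quantities in Lemma \ref{mean} split into nonnegative terms, each determined by the variables of a single $\mathcal B_y$. By \eqref{lll}, conditioning on $\mathcal G$ at most doubles their expectations. So by Markov's inequality there is $\tau$ such that $Z$ is symplectic and
\begin{equation}\label{end}
\cE(Z)\leqslant C\varepsilon(\delta),\qquad\int_X\frac{|\nabla\tau|}{|\tau|}\,dv\leqslant C_\delta\sqrt k\leqslant\delta k,
\end{equation}
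for all $k$ larger than some $k(\delta)$.

As $\tau$ is transverse to zero, we have the identity of currents $d(\nabla\tau/\tau)=2\pi i\,(Z-k\om)$. With \eqref{end}, it gives
\[
|(Z/k-\om,\psi)|\leqslant C\delta\,\|\psi\|_{C^1}
\]
for every smooth $2$--form $\psi$. We conclude by letting $\delta=\delta_k$ tend to $0$ so slowly that $k\geqslant k(\delta_k)$.
\end{proof}

\end{document}
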